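\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Stiff relativistic fluids with vorticity]{Optimal Well-Posedness and Global Accretion Flows for Stiff Relativistic Fluids with Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relativistic Euler equations with the stiff law $p=\varrho$, for flows with vorticity and without symmetry.

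First, we prove local well-posedness in $H^s(\R^d)$, $d=2,3$, for every $s$ above the scaling exponent $d/2$. The vorticity need only be bounded if $d=2$, and H\"older continuous if $d=3$. Earlier results required $s>\frac74$ and $s>2$ respectively, with smoother vorticity. The exponent $d/2$ is optimal.

Secondly, we prove that the Petrich--Shapiro--Teukolsky accretion flow onto any subextremal Kerr black hole is nonlinearly asymptotically stable. Small localized perturbations, with vorticity, give global classical solutions up to and including the event horizon.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
A perfect fluid with energy density $\varrho$, pressure $p$ and unit future timelike velocity $\mathbf u$, on a spacetime with metric $g$, satisfies
\begin{equation}\label{euler}
\dv_g\big((p+\varrho)\,\mathbf u\otimes\mathbf u+p\,g^{-1}\big)=0 .
\end{equation}
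Throughout this paper the fluid is stiff, meaning that $p=\varrho>0$. Sound then travels at the speed of light. We address two questions for flows with vorticity: how rough can the data be, and can solutions be global?

\subsection{Historical results}
The theory of symmetric hyperbolic systems gives local well-posedness in $H^s(\R^d)$ for $s>\frac d2+1$ \cite{Ma}. For irrotational flows, Smith and Tataru \cite{ST} lowered this to $s>\frac74$ for $d=2$ and $s>2$ for $d=3$. For general quasilinear wave equations these exponents cannot be improved; see for instance \cite{Li}. The same exponents were reached for the compressible Euler equations with vorticity by Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Wang \cite{Wa} and Andersson--Zhang \cite{AZ}. In the relativistic case they were reached by Yu \cite{Yu} for $d=3$, and by Zhang \cite{Z} for $d=2$.

The paper \cite{Z} is our starting point. For stiff fluids in the plane it proves well-posedness for data in $H^{7/4+}$ with vorticity in $H^{1+}$ \cite[Theorem 2.3]{Z}. Without vorticity it obtains well-posedness in $H^{1+}$, and global solutions for small data \cite[Theorem 2.4]{Z}.

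For a general pressure law, small data form shocks \cite{Ch}. Global solutions with vorticity are known on expanding spacetimes \cite{Sp} and, for the Chaplygin gas, under rotational symmetry \cite{HY}. For accretion onto a black hole, Moncrief \cite{Mo} proved linear stability of the spherical flow. Petrich, Shapiro and Teukolsky \cite{PST} found an explicit steady stiff flow on Kerr, using the linearity of the irrotational equations. We know of no earlier nonlinear stability theorem for an accretion flow outside symmetry.

\subsection{Motivation}
In \cite{Z}, vorticity costs three quarters of a derivative, and global existence is lost. We show that the first cost is not real, and that global existence survives when a black hole removes the vorticity.

The low regularity results above all bound the velocity in $L^1_tW^{1,\infty}_x$. Below $s=\frac74$ ($d=2$) or $s=2$ ($d=3$) this bound fails even for linear waves, by Knapp's example. We use instead the fact that fluid particles move more slowly than sound.
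\begin{itemize}
\item A transported quantity does not resonate with sound. Two integrations by parts in time show that bounded vorticity radiates only waves of regularity $H^s$, for any $s<2$.
\item A sound wave in $H^s$, $s>\frac d2$, has more than half a derivative in $L^2_t$ along every uniformly timelike curve. The linearized particle equation can then be solved by Young integration, although the velocity is not Lipschitz.
\item On Kerr, a stiff flow is a sum of linear waves, one launched at each integer time, with size controlled by the vorticity still outside the horizon. The inflow makes these sizes summable.
\end{itemize}

Several ideas come from earlier work. The splitting of the velocity into an elliptic part and a wave part is used in \cite{Wa,Z}. Our integration by parts is of the type introduced by Glassey and Strauss \cite{GS}. Solving an ODE by Young integration \cite{Yo} of a field averaged along curves is the idea of Catellier and Gubinelli \cite{CG}. We also use the truncation argument of Yudovich \cite{Yud} and the ghost weight of Alinhac \cite{Al}.

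\subsection{The good variables}
As in \cite{Z}, we rescale the velocity, setting $v=\sqrt{2\varrho}\,\mathbf u$. Let $v^\flat$ be the associated one-form. Then $2\varrho=-g(v,v)$, and \eqref{euler} is equivalent to
\begin{equation}\label{geo}
\dv_g v=0,\qquad i_v\,\dd v^\flat=0,\qquad v\ \text{future timelike}.
\end{equation}
The vorticity is the two-form $\dd v^\flat$. On Minkowski space $\R^{1+d}$ we write
\[
v=(\rho,m),\qquad U=(\rho-1,m),\qquad u=m/\rho,\qquad \omega=\curl m .
\]
The physical states form the open convex cone $\cC=\{\rho>|m|\}$.

\subsection{Wave-transport reduction}
Let $D_t=\partial_t+u\cdot\nabla$. On Minkowski space, \eqref{geo} reads
\begin{equation}\label{sys}
\partial_t\rho+\dv m=0,\qquad \partial_tm+\nabla\rho=F:=-\omega\times u .
\end{equation}
Taking the curl gives
\begin{equation}\label{vort}
D_t\omega=\omega\cdot\nabla u-\omega\dv u .
\end{equation}
For $d=2$, $\omega\times u$ means $\omega u^\perp$, and the term $\omega\cdot\nabla u$ is absent. Note that $D_tv=c(v)\nabla v$ for a smooth tensor $c$ on $\cC$.

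\subsection{The accretion flow}\label{s:kerr}
Let $|a|<M$, $r_\pm=M\pm\sqrt{M^2-a^2}$ and $S=r^2+a^2\cos^2\vartheta$. In ingoing coordinates $(\underline t,r,\vartheta,\varphi)$ the Kerr metric has volume density $S\sin\vartheta$, and
\[
Sg^{-1}=(r-r_+)(r-r_-)\partial_r^2+2(r^2+a^2)\partial_r\partial_{\underline t}+2a\partial_r\partial_\varphi+\partial_\vartheta^2+\Big(\frac{\partial_\varphi}{\sin\vartheta}+a\sin\vartheta\,\partial_{\underline t}\Big)^2 .
\]
Put $t=\underline t-r-2M\log(r-r_-)$ and $\bar v^\flat=-\dd t$. In the coordinates $(t,r,\vartheta,\varphi)$ we have $\bar v^\vartheta=0$ and
\begin{equation}\label{pst}
\begin{gathered}
S\bar v^r=-(r_+^2+a^2),\qquad S\bar v^\varphi=\frac{2aM}{r-r_-},\\
S\bar v^t=-Sg(\bar v,\bar v)=\frac{r+r_+}{r-r_-}(r^2+r_+^2+2a^2)-a^2\sin^2\vartheta>0 .
\end{gathered}
\end{equation}
So $\bar v$ is closed, divergence free, and uniformly timelike for $r\ge r_+$. It is the flow of \cite{PST} that is at rest at infinity.

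Let $x\in\Sigma=\{x\in\R^3:|x|\ge r_+\}$ be the point with polar coordinates $(r,\vartheta,\varphi)$. Norms of tensors on Kerr refer to their components in $(t,x)$. In these coordinates $g$, $g^{-1}$ and all their derivatives are bounded.

\subsection{Notations}
\begin{itemize}
\item $C^\alpha$ is the space of bounded H\"older functions, and $C^0$ stands for $L^\infty$.
\item A \emph{solution of class $(s,\alpha)$} on $[0,T]$ is a distributional solution of \eqref{sys}, with values in a compact subset of $\cC$, such that $U\in C_tL^2\cap L^\infty_tH^s$ and $\omega\in L^\infty_tC^\alpha$.
\item $P_\lambda$, $\lambda=1,2,4,\dots$, are Littlewood--Paley projections, with $P_1$ covering all low frequencies. We write $U_\lambda=P_\lambda U$, and similarly $U_{\le\lambda}$, $U_{>\lambda}$. Standard product and composition estimates can be found in \cite{BCD}.
\item $\Phi_\lambda(x)=\lambda^d\la\lambda x\ra^{-d-1}$. A function $y$ has \emph{frequency $\lambda$} if its Fourier transform is supported in $\lambda/2\le|\xi|\le2\lambda$. We then put $y^*=\Phi_\lambda*|y|$. For a smooth homogeneous multiplier $R$ of order $j$ we have $|R(D)y|\lesssim\lambda^jy^*$.
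\item $\cL=\partial_t-i|D|$. For a curve $X$, $f\circ X$ denotes $t\mapsto f(t,X(t))$.
\end{itemize}

\section{Main results}
\subsection{Statement of results}
The first theorem treats bounded vorticity in the plane.

\begin{theorem}\label{T1}
Let $d=2$ and $1<s<s_0<2$. Given $M_0>0$ and a compact set $\cK_0\subset\cC$, there are $T,M_1>0$ such that the following holds for all data $v_0$ with values in $\cK_0$ and
\[
\|U_0\|_{H^{s_0}}+\|\omega_0\|_{L^\infty}\le M_0 .
\]
\begin{enumerate}
\item There is a unique solution of class $(s,0)$ on $[0,T]$, and
\[
\|U\|_{L^\infty_tH^s}+\|\omega\|_{L^\infty_{t,x}}\le M_1 .
\]
\item The field $u$ has a unique flow, along which $\omega/\rho$ is constant.
\item If $U_0\in H^\infty$, the solution is smooth on $[0,T]$. On the given set of data, the solution map is continuous from $L^2$ to $C([0,T];H^{s'})$ for every $s'<s$.
\end{enumerate}
\end{theorem}

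For H\"older vorticity there is no loss in $s$, and we can treat three dimensions.

\begin{theorem}\label{T2}
Let $d\in\{2,3\}$, $\frac d2<s<2$ and $0<\alpha<s-\frac d2$. Given $M_0>0$ and a compact set $\cK_0\subset\cC$, there are $T,M_1>0$ such that the following holds for all data $v_0$ with values in $\cK_0$ and
\[
\|U_0\|_{H^s}+\|\omega_0\|_{C^\alpha}\le M_0 .
\]
There is a unique solution of class $(s,\alpha)$ on $[0,T]$, and
\[
\|U\|_{L^\infty_tH^s}+\|\omega\|_{L^\infty_tC^\alpha}\le M_1 .
\]
The field $u$ has a unique flow, consisting of $C^{1,\alpha}$ diffeomorphisms. Part \textup{(3)} of Theorem \ref{T1} holds as well.
\end{theorem}

The Sobolev exponent cannot be lowered.

\begin{theorem}\label{T3}
Let $d\in\{2,3\}$ and $\varepsilon>0$. There are irrotational Schwartz data with $\|U_0\|_{H^{d/2}}+\|U_0\|_{L^\infty}\le\varepsilon$ for which the solution reaches the boundary of $\cC$ no later than time $\varepsilon$.
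\end{theorem}

\begin{remark}
The exponent $d/2$ is the one left invariant by the scaling $v(\mu t,\mu x)$. It is a full derivative below the classical exponent. The hypotheses on $\omega_0$ are those of the classical incompressible theory; in particular Theorem \ref{T1} allows vortex patches. The loss of the timelike character as a mechanism of breakdown is discussed in \cite{Ga}.
\end{remark}

The last theorem is global in time.

\begin{theorem}\label{T4}
Let $|a|<M$. For every sufficiently large integer $N$ there are $L,C,\varepsilon_0>0$ with the following property. If
\[
\varepsilon:=\|r^L(v_0-\bar v)\|_{H^N(\Sigma)}\le\varepsilon_0 ,
\]
then \eqref{geo} has a unique classical solution on $\{t\ge0,\ r\ge r_+\}$ with data $v_0$. It is uniformly timelike, and for all $t\ge0$
\[
\|v-\bar v\|_{H^N(\Sigma)}+\la t\ra^{3/4}\|v-\bar v\|_{W^{1,\infty}(\Sigma)}+\la t\ra^{2}\|\dd v^\flat\|_{H^{N-1}(\Sigma)}\le C\varepsilon .
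\]
\end{theorem}

\begin{remark}
The vorticity in Theorem \ref{T4} need not have compact support, so it can be present at all times. The metric is fixed, and we have not optimized $L$ or the decay rates. We do not prove global existence with vorticity near the rest state of $\R^{1+2}$. That extension of \cite[Theorem 2.4]{Z} remains open.
\end{remark}

\subsection{Organization of the paper}
Section \ref{S3} contains the normal form and the energy estimate. Section \ref{S4} studies waves along timelike curves and constructs the flow. Uniqueness is proved in Section \ref{S5} and existence in Section \ref{S6}. Section \ref{S7} proves Theorems \ref{T3} and \ref{T4}.

\section{New structures and energy estimates}\label{S3}

\subsection{Hyperbolic reduction}
For a timelike field $v$ and a one-form $w$, put
\[
\mathcal S_vw=(\dv_gw)\,v^\flat-i_v\,\dd w .
\]

\begin{lemma}\label{L:sym}
We have $\mathcal S_vw=0$ if and only if $\dv_gw=0$ and $i_v\dd w=0$. The operator $\mathcal S_v$ is symmetric hyperbolic with respect to every spacelike foliation. Its energy flux through an outflow null boundary is nonnegative.
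\end{lemma}

\begin{proof}
Contracting with $v$ gives the first claim. The symbol at a covector $k$, paired with $w'$, is
\[
(k\cdot w)(v\cdot w')+(v\cdot w)(k\cdot w')-(v\cdot k)(w\cdot w') .
\]
This is symmetric in $w,w'$. For $w=w'$ it is twice the tensor $w\otimes w-\frac12(w\cdot w)g$ evaluated on $(k^\sharp,v)$. By the dominant energy condition it is definite for timelike $k$ and semidefinite for null $k$.
\end{proof}

Thus \eqref{geo} is the system $\mathcal S_vv^\flat=0$, and the classical theory \cite{Ma} applies. Data in $H^N$, $N\ge3$, have a unique local solution. It continues as long as $v$ is bounded and uniformly timelike, and $\nabla v\in L^1_tL^\infty_x$.

\subsection{A normal form}
Until the end of Section \ref{S6} we work on $\R^{1+d}$, with $\frac d2<s<2$ and $0\le\alpha<s-\frac d2$. The value $\alpha=0$ is allowed only for $d=2$. We use the following hypothesis.
\begin{itemize}
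\item[(H)] $v$ is a solution of class $(s,\alpha)$ on $[0,T]$, $T\le\frac12$, with values in a compact convex set $\cK\subset\cC$. Moreover $\|U\|_{L^\infty_tH^s}\le K$ and $\|\omega\|_{L^\infty_tC^\alpha}\le K_1$.
\end{itemize}
Fix $\theta<1$ with $|u|\le\theta$ on $\cK$. Implicit constants may depend on the exponents and on $\cK,K,K_1$. They never depend on frequencies or on lengths of time intervals.

Since $m\cdot F=0$, we have
\begin{equation}\label{L2}
\partial_t\tfrac12|U|^2+\dv\big((\rho-1)m\big)=0 .
\end{equation}
In particular $\|U(t)\|_{L^2}$ is constant. Put $z=\rho-1+i|D|^{-1}\dv m$. By \eqref{sys} and the Hodge decomposition,
\begin{equation}\label{z}
\cL z=i|D|^{-1}\dv F,\qquad U_\lambda=\operatorname{Re}R(D)z_\lambda+|D|^{-1}R'(D)\omega_\lambda\quad(\lambda\ge2),
\end{equation}
where $R,R'$ are homogeneous multipliers of order zero.

A \emph{symbol} is a smooth, possibly tensor valued, function $b(v,\nu)$ on $\cC\times\mathbb S^{d-1}$. Define
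\[
\widehat{\Op(b)G}(\xi)=\int e^{-ix\cdot\xi}\,b\big(v(x),\xi/|\xi|\big)\,G(x)\,dx .
\]
Expansion in spherical harmonics gives $\Op(b)G=\sum_kR_k(D)\big(b^k(v)G\big)$. Every $C^j(\cK)$ norm of $b^k$ decays faster than any power of $k$, while the symbol bounds of $R_k$ grow polynomially. Hence $\Op(b)$ obeys the same estimates as multiplication by a smooth function of $v$, followed by a multiplier of order zero.

\begin{lemma}\label{L:nf}
Assume \textup{(H)}. Let $G\in L^\infty_t(L^2\cap L^\infty)$ with $D_tG\in L^\infty_tL^2$. For every symbol $b$ there are symbols $b_1,b_2$ such that, away from $\xi=0$,
\[
\Op(b)G=\cL|D|^{-1}\Op(b_1)G-|D|^{-1}\Op(b_1)D_tG+|D|^{-1}\Op(b_2)(G\otimes\nabla v).
\]
Here $D_tG$ means $\partial_tG+\dv(uG)-G\dv u$.
\end{lemma}

\begin{proof}
Take $b_1=ib/(1+u\cdot\nu)$, which is smooth on $\cC$ because $|u|<1$. Apply
\[
\frac d{dt}\int f\,dx=\int(D_tf+f\dv u)\,dx
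\]
to $f=e^{-ix\cdot\xi}b_1G$. The Leibniz rule is valid because $v$ is bounded and $\nabla_{t,x}v\in L^2$. On the exponential, $D_t-i|\xi|$ gives the factor $-i|\xi|(1+u\cdot\nu)$, which turns $b_1$ into $|\xi|b$. The terms containing $D_tv$ or $\dv u$ are linear in $\nabla v$, and they define $b_2$.
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{P:en}
Assume \textup{(H)}. For $\lambda\ge2$ we can write $z_\lambda=y_\lambda+e_\lambda$, with both terms of frequency $\lambda$, so that
\begin{equation}\label{dec}
\|y_\lambda\|_{L^\infty_tL^2}+\|\cL y_\lambda\|_{L^\infty_tL^2}\lesssim\lambda^{-s},\qquad \|e_\lambda\|_{L^\infty_{t,x}}\lesssim\lambda^{-1-\alpha}.
\end{equation}
Moreover, with a constant $C_*$ depending only on $s$, $\cK$ and $K_1$,
\begin{equation}\label{en}
\|U(t)\|_{H^s}\le C_*\Big(\|U_0\|_{H^s}+\|\omega(t)\|_{H^{s-1}}+\int_0^t\|U\|_{H^s}\,dt'\Big).
\end{equation}
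\end{proposition}

\begin{proof}
By \eqref{z}, $\cL z=\Op(b)\omega$ for a symbol $b$. Lemma \ref{L:nf} and \eqref{vort} give
\[
\cL\big(z-|D|^{-1}\Op(b_1)\omega\big)=|D|^{-1}\Op(b')(\omega\otimes\nabla U).
\]
Apply $P_\lambda$, split $U=U_{\le\lambda}+U_{>\lambda}$, and use Lemma \ref{L:nf} again with $G=\omega\otimes\nabla U_{\le\lambda}$. Set
\begin{equation}\label{e}
e_\lambda=|D|^{-1}P_\lambda\Op(b_1)\omega+|D|^{-2}P_\lambda\Op(b_1')(\omega\otimes\nabla U_{\le\lambda}),
\end{equation}
and $y_\lambda=z_\lambda-e_\lambda$. In what follows $C$ does not depend on $K$. Since $\omega$ is bounded,
\begin{multline*}
\|\cL y_\lambda\|_{L^2}\le C\lambda^{-1}\|\nabla U_{>\lambda}\|_{L^2}\\
+C\lambda^{-2}\Big(\|\nabla\nabla_{t,x}U_{\le\lambda}\|_{L^2}+\big\||\nabla U|\,|\nabla U_{\le\lambda}|\big\|_{L^2}\Big).
\end{multline*}
Bernstein's inequality gives $\|\nabla U_{\le\lambda}\|_{L^\infty}\le C\lambda$. The Gagliardo--Nirenberg inequality gives $\|\nabla U_{\le\lambda}\|_{L^4}^2\le C\|\nabla^2U_{\le\lambda}\|_{L^2}$. So the product term is bounded by the other two.

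For $0<s-1<1$ and smooth $b$ we have
\[
\|b(v)\omega\|_{H^{s-1}}\le C\big(\|\omega\|_{H^{s-1}}+\|U\|_{H^{s-1}}\big).
\]
By \eqref{sys}, this implies $\|\partial_tU\|_{H^{s-1}}\le C\|U\|_{H^s}$. As $1<s<2$, summation over $\lambda$ now yields
\[
\sum_\lambda\lambda^{2s}\|\cL y_\lambda\|_{L^2}^2\le C\|U\|_{H^s}^2,\qquad
\sum_\lambda\lambda^{2s}\|e_\lambda\|_{L^2}^2\le C\big(\|\omega\|_{H^{s-1}}^2+\|U\|_{H^1}^2\big).
\]
This proves the first part of \eqref{dec}. The second part follows from \eqref{e}, because $\omega$ and $v$ are bounded in $C^\alpha$ and $\|\nabla U_{\le\lambda}\|_{L^\infty}\lesssim\lambda^{1-\alpha}$.

Finally, apply Duhamel's formula to $y_\lambda$ and use \eqref{z}. This gives \eqref{en} with an extra term $C\|U(t)\|_{H^1}$. We absorb it by interpolation with the conserved $L^2$ norm.
\end{proof}

\section{Estimates along timelike curves}\label{S4}

\subsection{Norms in time}
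Fix $\gamma\in(\frac12,1)$ such that
\[
\delta:=s-\tfrac d2-\alpha-(\gamma-\tfrac12)>0 .
\]
On an interval $I=[t_0,t_0+\tau]\subset[0,T]$ define
\begin{gather*}
\|f\|_{\cA}=\|f\|_{L^\infty(I)}+\tau^{\gamma-\frac12}\Big(\iint_{I^2}\frac{|f(t)-f(t')|^2}{|t-t'|^{1+2\gamma}}\,dt\,dt'\Big)^{1/2},\\
\|f\|_{\cY}=\Big\|\int_{t_0}^tf\Big\|_{\cA}.
\end{gather*}
After rescaling $I$ to $(0,1)$, these are equivalent to the $H^\gamma$ norm and to $\tau$ times the $H^{\gamma-1}$ norm. The $\cA$ norm decreases when $I$ shrinks. The space $\cA$ is an algebra, and smooth functions act on its bounded sets as Lipschitz maps.

For every $\lambda>0$ we have
\begin{gather}
\|fg\|_{\cY}\lesssim\|f\|_{\cY}\|g\|_{\cA},\qquad \|f\|_{\cY}\lesssim\tau^{1/2}\|f\|_{L^2(I)},\label{A1}\\
\|\dot f\|_{\cY}\lesssim\tau^{\gamma-\frac12}\big(\lambda^\gamma\|f\|_{L^2(I)}+\lambda^{\gamma-1}\|\dot f\|_{L^2(I)}\big),\label{A2}\\
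\lambda\|f-f^\lambda\|_{L^2(I)}+\|\partial_tf^\lambda\|_{L^2(I)}\lesssim\tau^{\frac12-\gamma}\lambda^{1-\gamma}\|f\|_{\cA}.\label{A3}
\end{gather}
Here $f^\lambda$ is the mean of $f$ if $\lambda\tau\le1$. Otherwise it is the mollification of $f$ at scale $1/\lambda$ with a nonnegative kernel, after even reflection at the endpoints.

The first bound in \eqref{A1} is Young's estimate. It holds because $H^\gamma(0,1)$ acts by multiplication on $H^{1-\gamma}(0,1)$, and hence on its dual. The other bounds are the usual interpolation and approximation inequalities.

We call a Lipschitz curve $X:I\to\R^d$ \emph{slow} if $|\dot X|\le\theta$. We call it \emph{admissible} if also $\|\dot X\|_{\cA}\le2$. Convex combinations of admissible curves are admissible.

\subsection{Linear estimates}

\begin{lemma}\label{L:rec}
Let $y$ have frequency $\lambda\ge2$, and put $f=\cL y$. If $X$ is slow, then
\begin{equation}\label{trace}
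\|y^*\circ X\|_{L^2(I)}\lesssim\lambda^{\frac{d-1}2}\big(\|y(t_0)\|_{L^2}+\|f\|_{L^1(I;L^2)}\big).
\end{equation}
If $X$ is admissible, then
\begin{equation}\label{rec}
\|y\circ X\|_{\cY}\lesssim\tau^{\gamma-\frac12}\lambda^{\gamma-1}\|y^*\circ X\|_{L^2(I)}+\tau^{\frac12}\lambda^{-1}\|f^*\circ X\|_{L^2(I)} .
\end{equation}
\end{lemma}

\begin{proof}
Translates of slow curves are slow. By Minkowski's inequality and Duhamel's formula, it is enough to prove \eqref{trace} with $f=0$ and with $y$ in place of $y^*$. The $TT^*$ kernel is an integral over $|\xi|\sim\lambda$ with phase $(t-t')|\xi|+(X(t)-X(t'))\cdot\xi$. The gradient of this phase has length at least $(1-\theta)|t-t'|$. So the kernel is $O(\lambda^d\la\lambda(t-t')\ra^{-2})$, and Schur's test gives \eqref{trace}.

If $\lambda\tau\le1$, then \eqref{rec} follows from \eqref{A1}. Let $\lambda\tau\ge1$. For $|w|\le\theta$, expand in spherical harmonics
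\[
\frac1{i(1+w\cdot\nu)}=\sum_kc_k(w)R_k(\nu),
\]
and put $\chi_k=|D|^{-1}R_k(D)y$. The chain rule gives
\[
y\circ X=\sum_kc_k(\dot X)\Big(\frac d{dt}(\chi_k\circ X)-\big(|D|^{-1}R_k(D)f\big)\circ X\Big).
\]
The norms $\|c_k(\dot X)\|_{\cA}$ decay rapidly in $k$. Up to a power of $k$,
\[
|\chi_k|\lesssim\lambda^{-1}y^*,\qquad |\nabla_{t,x}\chi_k|\lesssim y^*+\lambda^{-1}f^* .
\]
Now \eqref{rec} follows from \eqref{A1} and \eqref{A2}, since $\tau^{\gamma-\frac12}\lambda^{\gamma-2}\le\tau^{\frac12}\lambda^{-1}$.
\end{proof}

The next lemma describes the wave emitted by a single particle.

\begin{lemma}\label{L:em}
Let $X$ be admissible, $g\in\cA$ and $\lambda\ge2$. Let $b(w,k)$ be smooth and supported in $\frac12\le|k|\le2$. Define $\mathsf s$ by
\[
\hat{\mathsf s}(t,\xi)=\lambda\,g(t)\,b\big(\dot X(t),\xi/\lambda\big)\,e^{-i\xi\cdot X(t)} .
\]
Then $\mathsf s=\cL e+f$, where $e$ and $f$ have frequency $\lambda$ and
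\begin{gather*}
|e|\lesssim\|g\|_{\cA}\,\Phi_\lambda(x-X(t)),\qquad |f|\lesssim h(t)\,\Phi_\lambda(x-X(t)),\\
\|h\|_{L^2(I)}\lesssim\tau^{\frac12-\gamma}\lambda^{1-\gamma}\|g\|_{\cA}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $w=(\dot X)^\lambda$, so that $|w|\le\theta$. Put
\[
\hat e=g^\lambda\,\tilde b(w,\xi/\lambda)\,e^{-i\xi\cdot X},\qquad \tilde b(w,k)=\frac{i\,b(w,k)}{|k|+w\cdot k}.
\]
Computing $\cL e$, we see that $f=\mathsf s-\cL e$ satisfies the pointwise bound with
\[
h=\lambda|g-g^\lambda|+|\partial_tg^\lambda|+\|g\|_{L^\infty}\big(\lambda|\dot X-w|+|\dot w|\big).
\]
The bound for $h$ is \eqref{A3}.
\end{proof}

\subsection{The solution along curves}

\begin{proposition}\label{P:curve}
Assume \textup{(H)}. For every slow curve $X$,
\begin{equation}\label{c1}
\|v\circ X-v(t_0,X(t_0))\|_{\cA}\lesssim\tau^{\gamma-\frac12}.
\end{equation}
For every admissible curve $X$, all $\lambda\ge1$ and $j=1,2$,
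\begin{equation}\label{c2}
\|\nabla^jU_\lambda\circ X\|_{\cY}\lesssim\lambda^{j-1-\alpha}\big(\tau^{\gamma-\frac12}\lambda^{-\delta}+\tau\big).
\end{equation}
\end{proposition}

\begin{proof}
The block $\lambda=1$ is bounded together with the derivatives involved, so let $\lambda\ge2$. By \eqref{z} and \eqref{dec}, $U_\lambda$ is the sum of $\operatorname{Re}R(D)y_\lambda$ and a term of frequency $\lambda$ and size $O(\lambda^{-1-\alpha})$. By \eqref{sys}, $|\partial_tU_\lambda|\lesssim|\nabla U_\lambda|+1$. So \eqref{trace} gives
\[
\|U_\lambda\circ X\|_{L^2(I)}+\lambda^{-1}\Big\|\frac d{dt}(U_\lambda\circ X)\Big\|_{L^2(I)}\lesssim\lambda^{\frac{d-1}2-s}+\lambda^{-1}.
\]
Apply \eqref{A2} and sum over $\lambda$. The sum converges because $\gamma<1$ and $\gamma<s-\frac{d-1}2$. This proves \eqref{c1}.

For \eqref{c2}, apply \eqref{rec} to $\nabla^jR(D)y_\lambda$. Use \eqref{trace} and the bound $\|(\cL y_\lambda)^*\|_{L^\infty}\lesssim\lambda^{d/2-s}\le\lambda^{-\alpha}$. For the remaining part of $U_\lambda$, use the second bound in \eqref{A1}.
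\end{proof}

From now on $T$ is small, depending only on the exponents and on $\cK,K,K_1$. By \eqref{c1}, every integral curve of $u$ is then admissible.

\begin{lemma}\label{L:cmp}
Let $v$ and $\tilde v$ satisfy \textup{(H)}. Let $X,\tilde X$ be integral curves of $u,\tilde u$, and put $Z=\tilde X-X$. There is $c>0$ such that, if $\Lambda=2^N$, $N\ge1$ and $N\tau\le c$, then
\begin{multline}\label{cmp}
\|Z\|_{\cA}\le2|Z(t_0)|+C\|(\tilde U-U)_{\le\Lambda}\circ\tilde X\|_{\cY}\\
+C\tau^{1/2}\|\tilde U_{>\Lambda}\circ\tilde X-U_{>\Lambda}\circ X\|_{L^2(I)} .
\end{multline}
If $\alpha>0$, the condition $N\tau\le c$ is not needed.
\end{lemma}

\begin{proof}
We have $\dot Z=\Gamma\,(\tilde v\circ\tilde X-v\circ X)$, where $\Gamma$ is a smooth function of $\tilde v\circ\tilde X$ and $v\circ X$. By \eqref{c1}, $\|\Gamma\|_{\cA}\lesssim1$. With $X^\sigma=X+\sigma Z$,
\[
\tilde v\circ\tilde X-v\circ X=BZ+(\tilde U-U)_{\le\Lambda}\circ\tilde X+\tilde U_{>\Lambda}\circ\tilde X-U_{>\Lambda}\circ X,
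\]
where $B=\int_0^1\nabla U_{\le\Lambda}\circ X^\sigma\,d\sigma$. By \eqref{c2}, $\|B\|_{\cY}\lesssim\tau^{\gamma-\frac12}+N\tau$. If $\alpha>0$, the term $N\tau$ can be omitted. Now use $\|Z\|_{\cA}\le|Z(t_0)|+\|\dot Z\|_{\cY}$ and \eqref{A1}, and absorb the term $\Gamma BZ$.
\end{proof}

\subsection{The flow}

\begin{proposition}\label{P:flow}
Assume \textup{(H)}, let $\beta<1$, and let $T$ be small, depending also on $\beta$.
\begin{enumerate}
\item The field $u$ has a unique flow $X(t,a)$, $X(0,a)=a$. For $|a-a'|\le1$ we have $|X(t,a)-X(t,a')|\le8|a-a'|^\beta$. The same holds for $X(t,\cdot)^{-1}$.
\item If $\alpha>0$, then $\|X(\cdot,a)-X(\cdot,a')-(a-a')\|_{\cA}\le\frac12|a-a'|$ on $[0,T]$.
\item The measure $X(t,\cdot)_*da$ is comparable to $dx$. Moreover $\omega(t)\,dx=X(t,\cdot)_*(\varpi\,da)$, where $\varpi=\omega_0$ for $d=2$ and $\varpi=(\omega_0\cdot\nabla_a)X$ for $d=3$.
\end{enumerate}
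\end{proposition}

\begin{proof}
(1) Integral curves exist because $u$ is bounded and continuous. Use Lemma \ref{L:cmp} with $\tilde v=v$, and note that $\|U_{>\Lambda}\|_{L^\infty}\lesssim2^{-\kappa N}$ with $\kappa=s-\frac d2$. Cutting $[0,T]$ into $\lceil NT/c\rceil$ equal intervals, we obtain for small $T$
\[
\sup|Z|\le2^{1+NT/c}\big(|Z(0)|+2^{-\kappa N}\big).
\]
If $Z(0)=0$, let $N\to\infty$ to get $Z=0$. Otherwise take the least $N\ge1$ with $2^{-\kappa N}\le|Z(0)|$. This gives the H\"older bound with exponent $1-T/(c\kappa)$. The argument also works backward in time.

(2) Take $I=[0,T]$ and let $N\to\infty$ in the proof of Lemma \ref{L:cmp}. We get $\|Z\|_{\cA}\le2|Z(0)|$, and then $\|\dot Z\|_{\cY}\lesssim T^{\gamma-\frac12}|Z(0)|$.

(3) Let $d=3$. By (2), the map $(t,a)\mapsto(t,X(t,a))$ is bi-Lipschitz. The pullback of the bounded closed form $\dd v^\flat$ is therefore closed. By \eqref{geo} it is annihilated by $\partial_t$. So it does not depend on $t$, which is the stated formula.

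Let $d=2$. Spatial mollifications of $v$ are divergence free in spacetime, and their flows converge to $X$ by (1). Hence $X(t,\cdot)_*(\rho_0\,da)=\rho(t)\,dx$. It follows that $X(t,\cdot)_*(\omega_0\,da)$ is a bounded solution of $\partial_tf+\dv(uf)=0$, and so is $\omega$. Since $u\in L^\infty_tH^1$, the commutator lemma of \cite{DL} shows that $|f|$ solves this equation whenever a bounded $f$ does. As $u$ is bounded, bounded solutions are therefore unique.
\end{proof}

\section{Uniqueness of solutions}\label{S5}

\begin{proposition}\label{P:uniq}
Two solutions of class $(s,\alpha)$ with the same data coincide.
\end{proposition}

We may assume that both solutions satisfy (H). It suffices to prove the claim for $T$ small in terms of the constants in (H), since the argument can then be repeated. Let $X,\tilde X$ be the two flows, and put
\[
Z=\tilde X-X,\qquad X^\sigma=X+\sigma Z,\qquad V=\tilde U-U .
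\]
On a subinterval $I=[t_0,t_0+\tau]$ let
\[
Q=\Big(\int\|Z(\cdot,a)\|_{\cA}^2\,da\Big)^{1/2}.
\]
This is finite, because $Z(0)=0$ and $\dot Z\in L^\infty_tL^2_a$.

\subsection{The difference of the fields}

\begin{lemma}\label{L:diff}
On $I$ we have $\|V_1\|_{L^\infty_tL^2}\lesssim\|V_1(t_0)\|_{L^2}+Q$. For $\lambda\ge2$ we can write $V_\lambda=\operatorname{Re}R(D)y_\lambda+E_\lambda$, where $y_\lambda$ has frequency $\lambda$ and
\begin{gather*}
\|E_\lambda\|_{L^\infty_tL^2}\lesssim Q,\qquad \|y_\lambda(t_0)\|_{L^2}\lesssim\|V_\lambda(t_0)\|_{L^2}+Q,\\
\|\cL y_\lambda\|_{L^2_{t,x}}\lesssim\tau^{\frac12-\gamma}\lambda^{1-\gamma}Q .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Step 1: a homotopy formula.} Let $\varpi^\sigma=\omega_0$ for $d=2$, and $\varpi^\sigma=(\omega_0\cdot\nabla_a)X^\sigma$ for $d=3$. For almost every $a$ we have $\|\varpi^\sigma(\cdot,a)\|_{\cA}\lesssim1$. For $d=3$ this follows from Proposition \ref{P:flow}(2), since a Lipschitz map into $H^\gamma(0,T)$ is differentiable almost everywhere. Define
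\begin{align*}
\Theta&=-\int_0^1\!\!\int(\varpi^\sigma\times Z)\,\delta(x-X^\sigma)\,da\,d\sigma,\\
\pi&=\int_0^1\!\!\int(\varpi^\sigma\times\dot X^\sigma)\cdot Z\;\delta(x-X^\sigma)\,da\,d\sigma .
\end{align*}
We claim that
\begin{equation}\label{hom}
\tilde\omega-\omega=\curl\Theta,\qquad \tilde F-F=\partial_t\Theta+\nabla\pi .
\end{equation}
For $d=2$ these identities hold for each label $a$ separately. Indeed, with $\delta_\sigma=\delta(x-X^\sigma)$,
\[
\partial_\sigma\delta_\sigma=\curl(-Z^\perp\delta_\sigma),\qquad
\partial_\sigma\big(-(\dot X^\sigma)^\perp\delta_\sigma\big)=\partial_t(-Z^\perp\delta_\sigma)+\det(\dot X^\sigma,Z)\nabla\delta_\sigma .
\]
For $d=3$, Proposition \ref{P:flow}(2) shows that each $X^\sigma(t,\cdot)$ is bi-Lipschitz, with an inverse $Y$ that is Lipschitz in $(t,x,\sigma)$. Regard $\omega_0$ as a closed two-form. Then $Y^*\omega_0$ is closed in $(t,x,\sigma)$. Its restrictions to $\sigma=0$ and $\sigma=1$ are $\dd v^\flat=\omega+\dd t\wedge F$ and $\dd\tilde v^\flat$. Their difference is therefore the differential of
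\[
\int_0^1i_{\partial_\sigma}Y^*\omega_0\,d\sigma=\Theta\cdot\dd x-\pi\,\dd t ,
\]
which is \eqref{hom}. Combining \eqref{hom} with \eqref{z}, we get
\begin{equation}\label{dz}
\cL\big(\tilde z-z-i|D|^{-1}\dv\Theta\big)=-\dv\Theta-i|D|\pi .
\end{equation}

\emph{Step 2: $d=3$.} After applying $P_\lambda$, the right side of \eqref{dz} is an integral in $(a,\sigma)$ of sources as in Lemma \ref{L:em}. The curve is $X^\sigma(\cdot,a)$, and $g$ is a component of $\varpi^\sigma\otimes Z$, so $\|g\|_{\cA}\lesssim\|Z(\cdot,a)\|_{\cA}$. Since $X^\sigma(t,\cdot)_*da\lesssim dx$, Schur's test gives
\begin{equation}\label{schur}
\Big\|\int\Phi_\lambda\big(x-X^\sigma(t,a)\big)h(a)\,da\Big\|_{L^2_x}\lesssim\|h\|_{L^2}.
\end{equation}
Let $e$ and $f$ be the integrals in $(a,\sigma)$ of the functions given by Lemma \ref{L:em}. Put
\[
y_\lambda=P_\lambda\big(\tilde z-z-i|D|^{-1}\dv\Theta\big)-e ,
\]
so that $\cL y_\lambda=f$. By \eqref{schur}, $f$ obeys the required bound, and $e$ and $P_\lambda\Theta$ are $O(Q)$ in $L^\infty_tL^2$. By \eqref{hom}, so is $|D|^{-1}P_\lambda(\tilde\omega-\omega)$. With \eqref{z}, this proves the claims for $\lambda\ge2$.

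\emph{Step 3: $d=2$.} Now $X^\sigma$ need not be injective, so we split the labels into two sets.

For labels with $\lambda\|Z(\cdot,a)\|_{\cA}\le1$, we have $\Phi_\lambda(x-X^\sigma)\lesssim\Phi_\lambda(x-X)$. So \eqref{schur} holds for $h$ supported on these labels. We treat their contribution as in Step 2.

For the other labels we do not use \eqref{hom}, and we estimate the two solutions separately. The contribution of such a label to $P_\lambda\cL z$ is a source as in Lemma \ref{L:em}, with curve $X(\cdot,a)$ and the constant amplitude $g=\omega_0(a)/\lambda$. Its contribution to $|D|^{-1}\omega_\lambda$ is $O(|g|\Phi_\lambda(x-X))$. Here $|g|\lesssim\|Z(\cdot,a)\|_{\cA}$. The same holds for $\tilde v$, and \eqref{schur} is valid for $\sigma=0,1$. So we obtain the same bounds.

\emph{Step 4: $\lambda=1$.} Since $|Z|\le2T\le1$, \eqref{schur} holds for all labels. By \eqref{hom}, $V_1-(0,P_1\Theta)$ solves the linear acoustic system with source $P_1(-\dv\Theta,\nabla\pi)$. Both this source and $P_1\Theta$ are $O(Q)$ in $L^\infty_tL^2$. The $L^2$ energy estimate finishes the proof.
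\end{proof}

\subsection{Proof of Proposition \ref{P:uniq}}
Let $\Lambda=2^N$ and $N\tau\le c$. Put
\[
W(t)=\sum_{\lambda\le\Lambda}\lambda^{\gamma-1}\|V_\lambda(t)\|_{L^2}.
\]
By Lemma \ref{L:diff} and Duhamel's formula,
\begin{equation}\label{W}
\sup_IW+\sum_{2\le\lambda\le\Lambda}\lambda^{\gamma-1}\|y_\lambda\|_{L^\infty_tL^2}\lesssim W(t_0)+\big(1+N\tau^{1-\gamma}\big)Q .
\end{equation}
Apply \eqref{rec} to $R(D)y_\lambda$, and \eqref{A1} to $E_\lambda$ and $V_1$, along each curve $\tilde X(\cdot,a)$. Take the $L^2_a$ norm and change variables. With \eqref{W}, we get
\[
\big\|\,\|V_{\le\Lambda}\circ\tilde X\|_{\cY}\big\|_{L^2_a}\lesssim\tau^\gamma W(t_0)+\big(\tau^\gamma+\tau^{1-\gamma}+N\tau\big)Q .
\]
The last term in \eqref{cmp} is $O(\Lambda^{-1})$ in $L^2_a$, because $s>1$. If $c$ and $T$ are small, \eqref{cmp} therefore gives
\[
Q\lesssim\|Z(t_0)\|_{L^2}+\tau^\gamma W(t_0)+2^{-N}.
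\]
Put $\mathcal E=\|Z\|_{L^2}+\tau^\gamma W$. Using \eqref{W} once more, we find
\[
\sup_I\mathcal E\le C_1\big(\mathcal E(t_0)+2^{-N}\big),
\]
with $C_1\ge1$ independent of $N$, $\tau$ and $T$.

Cut $[0,T]$ into $n=\lceil NT/c\rceil$ equal intervals. Since $\mathcal E(0)=0$, we get $\sup_t\|Z(t)\|_{L^2}\le nC_1^n2^{-N}$. If $C_1^{T/c}<2$, this tends to zero as $N\to\infty$. So $\tilde X=X$, and hence $\tilde u=u$ and $\tilde\omega=\omega$. Then $V$ solves the homogeneous acoustic system with zero data, and $V=0$. \qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S6}

\subsection{Reduction to smooth initial data}
Put $\alpha=0$ in the setting of Theorem \ref{T1}. Let $\cK\subset\cC$ be a compact convex neighborhood of the convex hull of $\cK_0$.

\begin{proposition}\label{P:smooth}
There are $T,K,K_1$, depending only on the exponents, $\cK$ and $M_0$, with the following property. All $H^\infty$ data with values in the convex hull of $\cK_0$ that obey the bound of Theorem \ref{T1} or \ref{T2} have a smooth solution satisfying \textup{(H)}. If $\alpha>0$, then $\nabla_aX$ is bounded in $C^\alpha$ by a constant with the same dependence.
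\end{proposition}

Let us deduce the theorems. Mollify the data, and apply the proposition. The solutions are bounded in $L^\infty_tH^s$ and Lipschitz in time with values in $L^2$. By \eqref{L2},
\[
\int_{|x|\ge R+t}|U(t)|^2\,dx\le\int_{|x|\ge R}|U_0|^2\,dx .
\]
So a subsequence converges in $C([0,T];H^{s'})$ for every $s'<s$, and in particular uniformly. The limit solves \eqref{sys} and satisfies (H). It is unique by Proposition \ref{P:uniq}. The same compactness argument, together with uniqueness, gives continuous dependence. The statements about the flow follow from Proposition \ref{P:flow} and the uniform bound for $\nabla_aX$.

\subsection{A bootstrap argument}\label{s:boot}
Suppose that a smooth solution satisfies (H). We claim that, for $T$ small depending on $K$ and $K_1$,
\begin{equation}\label{wb}
\|\omega(t)\|_{C^\alpha}+\|\omega(t)\|_{H^{s-1}}\le M_* ,
\end{equation}
where $M_*$ does not depend on $K$ or $K_1$. We use below that $\|U(t)-U_0\|_{H^{s-1}}\lesssim T$.

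\emph{The case $\alpha=0$.} Put $q=\omega/\rho$. Then $q(t)=q_0\circ X(t,\cdot)^{-1}$, which bounds $\omega$ in $L^\infty$. Also $\|q_0\|_{H^{s_0-1}}\le C$. In this paragraph $C$ depends only on the exponents, $\cK$ and $M_0$. Choose $\beta<1$ with $\beta(s_0-1)>s-1$. For $|h|\le1$ take a dyadic $\mu\sim|h|^{-\beta}$. By Proposition \ref{P:flow},
\begin{align*}
\|q(t,\cdot+h)-q(t)\|_{L^2}&\le C\|P_{>\mu}q_0\|_{L^2}+C|h|^\beta\big\|\Phi_\mu*|\nabla P_{\le\mu}q_0|\big\|_{L^2}\\
&\le C|h|^{\beta(s_0-1)} .
\end{align*}
So $\|q(t)\|_{H^{s-1}}\le C$, and \eqref{wb} follows from $\omega=\rho q$.

\emph{The case $\alpha>0$.} Take $I=[0,T]$. Put $J=\nabla_aX$ and $A=\nabla u\circ X$, so that $\dot J=AJ$. For a function $f$ of the label, write $[f]=f(a)-f(a')$. Use \eqref{c2} with $j=1$, and with $j=2$ along the curves interpolating $X(\cdot,a)$ and $X(\cdot,a')$. With Proposition \ref{P:flow}(2), this gives
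\[
\|[\nabla U_\lambda\circ X]\|_{\cY}\lesssim T^{\gamma-\frac12}\lambda^{-\alpha}\min(1,\lambda|a-a'|).
\]
Summing over $\lambda$,
\[
\|\nabla v\circ X\|_{\cY}\lesssim T^{\gamma-\frac12},\qquad \|[\nabla v\circ X]\|_{\cY}\lesssim T^{\gamma-\frac12}|a-a'|^\alpha .
\]
The equation $\frac d{dt}(v\circ X)=(c(v)\nabla v)\circ X$ and \eqref{A1} give
\[
\|[v\circ X]\|_{\cA}\lesssim|a-a'|^\alpha+T^{\gamma-\frac12}\|[v\circ X]\|_{\cA},
\]
and the last term can be absorbed. Since $\nabla u=u'(v)\nabla v$, we conclude that
\begin{equation}\label{Ab}
\|A\|_{\cY}\lesssim T^{\gamma-\frac12},\qquad \|[A]\|_{\cY}\lesssim T^{\gamma-\frac12}|a-a'|^\alpha .
\end{equation}
The equation for $J$ and \eqref{A1} now give $\|J-\mathrm{Id}\|_{\cA}\lesssim T^{\gamma-\frac12}$ and
\[
\|[J]\|_{\cA}\lesssim\|[A]\|_{\cY}\lesssim\min\big(T^{\gamma-\frac12}|a-a'|^\alpha,\ T^{\frac12}\|[A]\|_{L^2(I)}\big).
\]
The first alternative gives $\|J(t)-\mathrm{Id}\|_{C^\alpha}\lesssim T^{\gamma-\frac12}$. Insert the second into the Gagliardo seminorm. As $X(t,\cdot)$ is bi-Lipschitz, we get
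\[
\|J(t)\|_{\dot H^{s-1}}\lesssim T\|\nabla u\|_{L^\infty_tH^{s-1}}\lesssim T .
\]
Finally,
\begin{equation}\label{cauchy}
\omega\circ X=\frac{\omega_0}{\det J}\quad(d=2),\qquad \omega\circ X=\frac{J\omega_0}{\det J}\quad(d=3).
\end{equation}
This proves \eqref{wb} for small $T$.

To close the bootstrap, choose $K_1=2M_*$. This fixes $C_*\ge1$ in \eqref{en}. Then choose $K=2C_*(M_0+M_*+1)$, and finally $T$ small, with $TK\le1$. The estimates \eqref{wb} and \eqref{en} improve the two bounds in (H) by a factor two. By interpolation, $\|v(t)-v_0\|_{L^\infty}$ is bounded by a positive power of $T$, so $v$ stays in the interior of $\cK$. Hence (H) holds on the part of $[0,T]$ where the smooth solution exists.

\subsection{Higher regularity}
Suppose that the maximal time of smooth existence is $T^*\le T$. We show that $\nabla v\in L^1(0,T^*;L^\infty)$, which is a contradiction. Constants may now depend on the smooth solution on compact subintervals of $[0,T^*)$.

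If $\alpha=0$, then $q_0$ is Lipschitz, and Proposition \ref{P:flow}(1) bounds $\omega$ in a H\"older space on $[0,T^*)$. So we may assume $\alpha>0$ in all cases. Start the flow at a time $t_0$ so close to $T^*$ that the estimates of Section \ref{s:boot} hold on each $I=[t_0,t]$, $t<T^*$. Fix $0<\kappa<\alpha$. Multiplication by $C^\alpha$ functions is bounded on $H^\kappa$.

The tensor $J'=\nabla_aJ$ solves $\dot J'=AJ'+(\nabla^2u\circ X)(J,J)$, with zero data. By \eqref{A1} and \eqref{Ab},
\begin{align*}
\|J'\|_{\cA}&\lesssim\|\nabla^2u\circ X\|_{L^2(I)},\\
\|[J']\|_{\cA}&\lesssim\|[\nabla^2u\circ X]\|_{L^2(I)}+|a-a'|^\alpha\|\nabla^2u\circ X(\cdot,a')\|_{L^2(I)} .
\end{align*}
So $\|\nabla J(t)\|_{H^\kappa}\lesssim\|U\|_{L^2(I;H^{2+\kappa})}$. By \eqref{cauchy},
\begin{equation}\label{wh}
\|\omega(t)\|_{H^{1+\kappa}}\lesssim1+\|U\|_{L^2(I;H^{2+\kappa})}.
\end{equation}

Now repeat the proof of Proposition \ref{P:en} without splitting $U$. That is, take $G=\omega\otimes\nabla U$ in the second application of Lemma \ref{L:nf}. Then
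\[
\cL y_\lambda=|D|^{-2}P_\lambda\big(\Op(b)(\omega\otimes\nabla^2U)+\Op(b')(\omega\otimes\nabla U\otimes\nabla U)\big)
\]
for some symbols $b,b'$. We have $\|\nabla U\otimes\nabla U\|_{H^\kappa}\lesssim\|U\|_{L^\infty}\|U\|_{H^{2+\kappa}}$ and $1+\kappa<s$. Therefore
\begin{align*}
\sum_\lambda\lambda^{4+2\kappa}\|\cL y_\lambda\|_{L^2}^2&\lesssim\|U\|_{H^{2+\kappa}}^2,\\
\sum_\lambda\lambda^{4+2\kappa}\|e_\lambda\|_{L^2}^2&\lesssim1+\|\omega\|_{H^{1+\kappa}}^2 .
\end{align*}
With \eqref{wh} and Gronwall's inequality, this bounds $U$ in $H^{2+\kappa}$ up to time $T^*$. For $d=2$ we conclude by Sobolev embedding.

For $d=3$, $\nabla U$ is now bounded in $L^6$. So $\|e_\lambda\|_{L^\infty}\lesssim\lambda^{-1-\alpha}+\lambda^{-3/2}$. The Strichartz estimate \cite[Chapter 8]{BCD} gives
\[
\|\nabla y_\lambda\|_{L^p_tL^\infty_x}\lesssim\lambda^{\frac12-\frac1p-\kappa}\qquad(p>2),
\]
which is summable for $p$ close to $2$. By \eqref{z}, $\nabla v\in L^1_tL^\infty_x$. This proves Proposition \ref{P:smooth}. \qed

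\section{Proof of Theorems \ref{T3} and \ref{T4}}\label{S7}

\subsection{Proof of Theorem \ref{T3}}
Let $\phi$ be a real Schwartz function with $\phi(0)=1$ and Fourier support in $1\le|\xi|\le2$. Let $U$ solve \eqref{sys} with $F=0$ and
\[
U(\varepsilon,x)=\Big(-\frac1N\sum_{j=N+1}^{2N}\phi(2^jx),\ 0\Big).
\]
Then $\curl m=0$. So $v$ solves the Euler equations as long as it stays in $\cC$. By orthogonality, $\|U(0)\|_{H^{d/2}}\lesssim N^{-1/2}$. By dispersion, $\|U(0)\|_{L^\infty}\lesssim(2^N\varepsilon)^{-\frac{d-1}2}$. On the other hand, $v(\varepsilon,0)=0$. It remains to take $N$ large. \qed

\subsection{Linear waves on Kerr}
We use two published estimates. Let $|a|<M$ and $r_*=r+2M\log r$. Let $\Box_g\psi=0$ on $\{t\ge0,\ r\ge r_+\}$, with $\psi(0,x)\to0$ as $r\to\infty$. First, for every $N$,
\begin{equation}\label{K1}
\|\dd\psi(t)\|_{H^N(\Sigma)}\le C_N\|\dd\psi(0)\|_{H^N(\Sigma)} .
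\end{equation}
This is the boundedness theorem of Dafermos, Rodnianski and Shlapentokh-Rothman \cite[Theorems 3.1 and 3.2]{DRS}. Secondly, there is an integer $\ell$, which we take to be at least $10$, such that
\begin{equation}\label{K2}
|\psi(t,x)|\le C\la t\ra^{-1}\la t-r_*\ra^{-2}\|r^\ell\dd\psi(0)\|_{H^\ell(\Sigma)} .
\end{equation}
This is the main theorem of Tataru \cite{Ta}, stated with a stronger norm on the data. Its hypotheses, energy boundedness and weak local energy decay, hold for $|a|<M$ by \cite{DRS}. Our slices are spacelike, cross the future horizon, and differ from Boyer--Lindquist slices by a constant plus $O(1/r)$ at infinity, so both results apply to them.

On unit spacetime cubes we interpolate between \eqref{K2} and the $C^8$ bound that follows from \eqref{K1}. This gives
\begin{equation}\label{K3}
|\dd\psi|+|\nabla\dd\psi|\le C\la t\ra^{-3/4}\la t-r_*\ra^{-3/2}\|r^\ell\dd\psi(0)\|_{H^\ell(\Sigma)} .
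\end{equation}

\subsection{The bootstrap assumption}
Fix $N\ge\ell$. By Lemma \ref{L:sym}, no boundary condition is needed at $r=r_+$. A local solution is obtained by extending the data slightly into the black hole, where the cylinders $r=\mathrm{const}$ are spacelike, and restricting the result. It continues while $v-\bar v$ is small in $H^N$.

Let $u^i=v^i/v^t$ and $D_t=\partial_t+u^i\partial_i$. By \eqref{pst}, the background velocity satisfies
\begin{equation}\label{inflow}
\bar u^r\le-c\,r^{-2},\qquad |\nabla^k\bar u|\le C_kr^{-2-k}.
\end{equation}
Put
\[
h(t,r)=\la t\ra^{-2}+\sum_{j\ge0}\la j\ra^{-2}\la t-j-r_*\ra^{-3/2}.
\]
We assume that on $[0,T]$, for a small constant $\varepsilon_1$,
\begin{equation}\label{BA}
\|v-\bar v\|_{H^N}\le\varepsilon_1,\qquad |v-\bar v|+|\nabla(v-\bar v)|\le\varepsilon_1h .
\end{equation}
The constants below do not depend on $T$.

\subsection{Decay of the vorticity}
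Let $\omega(t)$ be the restriction of $\dd v^\flat$ to the slice at time $t$. By \eqref{geo}, $(\partial_t+\mathrm{Lie}_u)\omega=0$. Let $\eta$ be the one-form on $\Sigma$ that solves $(\partial_t+\mathrm{Lie}_u)\eta=0$, with $\eta(0)$ the restriction of $v_0^\flat-\bar v^\flat$. No boundary condition is needed, since $u^r<0$ on the horizon. As $\bar v^\flat$ is closed, $\dd\eta=\omega$ at all times.

\begin{lemma}\label{L:drain}
If $L$ is large and $\varepsilon_1$ is small, depending on $N$, then
\[
\|r^\ell\eta(t)\|_{H^{N-1}}+\|r^\ell\omega(t)\|_{H^{N-1}}\le C\varepsilon\la t\ra^{-2}.
\]
\end{lemma}

\begin{proof}
The function
\[
G=\int_{-\infty}^t\la\sigma\ra^{-2}d\sigma+\sum_{j\ge0}\la j\ra^{-2}\int_{-\infty}^{t-j-r_*}\la\sigma\ra^{-3/2}d\sigma
\]
is bounded. Since $u^r\le C\varepsilon_1$, we have $D_tG\ge h/2$. By \eqref{inflow} and \eqref{BA}, for a small constant $c_0>0$,
\[
D_t\log(r^3+c_0t)\le C\varepsilon_1h,\qquad D_t\log r\le-c\,r^{-3}+C\varepsilon_1h .
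\]
For $A\ge\ell$ define the weight
\[
\mu=(r^3+c_0t)^{N+1}\,r^A\,e^{-G}.
\]
If $\varepsilon_1$ is small depending on $N$ and $A$, then
\begin{equation}\label{mu}
D_t\log\mu\le-cA\,r^{-3}-h/4 .
\end{equation}

Let $f$ be $\eta$ or $\omega$, and put $E_j=\sum_{i\le j}\|\mu\nabla^if\|_{L^2}$, with $E_{-1}=0$. For $j\le N-1$, the quantity $D_t\nabla^jf$ is a sum of products $\nabla^ku\,\nabla^{j+1-k}f$ with $1\le k\le j+1$. We estimate these in the weighted $L^2$ energy identity, whose boundary term has a favorable sign.
\begin{itemize}
\item The terms with $k=1$, and the term containing $\dv u$, have coefficients at most $C_N(r^{-3}+\varepsilon_1h)$. They are absorbed by \eqref{mu} if we choose first $A$ large and then $\varepsilon_1$ small.
\item For $2\le k\le N-2$, $\nabla^ku$ is bounded. These terms are $O(E_{j-1})$.
\item For $k\ge N-1$, $\nabla^ku$ is bounded in $L^2$. The weight varies by a bounded factor on unit cubes. So Sobolev embedding gives $\|\mu\nabla^{j+1-k}f\|_{L^\infty}\le CE_{j+3-k}\le CE_{j-1}$.
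\end{itemize}
Hence $E_j(t)\le E_j(0)+C\int_0^tE_{j-1}\,dt'$. With $L=3(N+1)+A$ we have $E_j(0)\le C\varepsilon$. By induction, $E_{N-1}(t)\le C\varepsilon\la t\ra^{N-1}$. The lemma follows because $\mu\ge c\la t\ra^{N+1}r^\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
The form $\eta$ has one derivative less than $v$, so we first modify it. Extend $\eta$ into the ball $|x|<r_+$ by a finite linear combination of pullbacks under radial reflections, followed by a cutoff. Pullbacks commute with $\dd$. So the bounds of Lemma \ref{L:drain} hold on $\R^3$ for the extension and its differential, with the weight $\la r\ra^\ell$. Put
\[
\eta'=\eta+\nabla(1-\Delta)^{-1}\dv\eta=(1-\Delta)^{-1}(\eta+\curl\curl\eta),
\]
using the Euclidean operators. On $\Sigma$ we then have
\begin{equation}\label{eta}
\dd\eta'=\omega,\qquad \|r^\ell\eta'(t)\|_{H^N}\le C\varepsilon\la t\ra^{-2}.
\end{equation}

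Let $k\in[0,T]$ be an integer. Regard $\eta'(k)$ as a spacetime one-form at $t=k$, with zero $\dd t$ component. The restriction of $v^\flat-\bar v^\flat-\eta'(k)$ to the slice $t=k$ is closed, and $\Sigma$ is simply connected. So there is a solution of $\Box_g\phi_k=0$ in $t\ge k$ with
\[
\dd\phi_k=v^\flat-\bar v^\flat-\eta'(k)\quad\text{at }t=k .
\]
Put $w_k=v^\flat-\bar v^\flat-\dd\phi_k$. The form $\bar v^\flat+\dd\phi_k$ is closed and divergence free, so it is annihilated by $\mathcal S_v$. Therefore
\[
\mathcal S_vw_k=0 .
\]
This is a linear, homogeneous, symmetric hyperbolic system. By \eqref{BA}, its coefficients are sums of smooth functions with bounded derivatives and functions bounded in $H^N$. The standard weighted $H^N$ energy estimate on a unit time interval, together with \eqref{eta}, gives
\begin{equation}\label{wk}
\|r^\ell w_k(t)\|_{H^N}\le C\varepsilon\la k\ra^{-2},\qquad t\in[k,k+1]\cap[0,T].
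\end{equation}

Put $\psi_0=\phi_0$ and $\psi_k=\phi_k-\phi_{k-1}$ for $k\ge1$. For $k\ge1$ we have $\dd\psi_k=w_{k-1}-w_k$ at $t=k$. So, by \eqref{wk} and the assumption on the data,
\[
\|r^\ell\dd\psi_k(k)\|_{H^N}\le C\varepsilon\la k\ra^{-2}\qquad(k\ge0).
\]
We choose the additive constants so that $\psi_k(k,x)\to0$ as $r\to\infty$. For $t\in[k,k+1]\cap[0,T]$,
\[
v^\flat-\bar v^\flat=\sum_{j=0}^k\dd\psi_j+w_k .
\]
The metric is stationary, so \eqref{K1} and \eqref{K3} apply to each $\psi_j$ with initial time $j$. We obtain $\|v-\bar v\|_{H^N}\le C\varepsilon$ and
\begin{multline*}
|v-\bar v|+|\nabla(v-\bar v)|\\
\le C\varepsilon\Big(\la t\ra^{-2}+\sum_{0\le j\le t}\la j\ra^{-2}\la t-j\ra^{-3/4}\la t-j-r_*\ra^{-3/2}\Big).
\end{multline*}
The right side is at most $C\varepsilon\min(h,\la t\ra^{-3/4})$. If $C\varepsilon_0\le\varepsilon_1/2$, this improves \eqref{BA}. By continuity the solution is global, and these bounds hold for all $t\ge0$. Finally, $\dd v^\flat$ is determined by $\omega$ and $u$ through $i_v\dd v^\flat=0$. Its decay therefore follows from Lemma \ref{L:drain}. \qed

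\end{document}
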